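# The $L^p$ Dirichlet problem for Dahlberg–Kenig–Pipher operators: a geometric characterization without connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^{n+1}$, $n\ge2$, be any open set with Ahlfors regular boundary. Let $L$ be a divergence form elliptic operator satisfying the weak Dahlberg–Kenig–Pipher condition, with arbitrarily large constant. We prove that the $L^p$ Dirichlet problem for $L$ is solvable for some $p<\infty$ if and only if $\Omega$ has interior big pieces of chord-arc domains. Neither Harnack chains nor corkscrews are assumed. We deduce this from a theorem about elliptic measure with a single pole.

## 1. Introduction

Throughout, $n\ge 2$, $\Omega\subset\mathbb R^{n+1}$ is open, and $E=\partial\Omega$ is Ahlfors regular (ADR). This means that $\sigma=\mathcal H^n|_E$ satisfies $\sigma(B(x,r))\approx r^n$ for $x\in E$ and $r<\operatorname{diam}E$. Put $\delta=\operatorname{dist}(\cdot,E)$. A measure on $\Omega$ is *Carleson* if it gives mass $O(r^n)$ to balls of radius $r$ centered on $E$.

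Let $L=-\operatorname{div}A\nabla$, where $A$ is real, bounded, uniformly elliptic and not necessarily symmetric. Let $\omega^X$ be its elliptic measure. We write $\langle f\rangle_B$ for the mean of $f$ on $B$. We call $A$ *weak DKP* (compare [DLM]) if
$$\alpha(X)^2\,\frac{dX}{\delta(X)}\ \text{ is Carleson},\qquad \alpha(X)^2=\inf_{A'\text{ constant}}\big\langle|A-A'|^2\big\rangle_{B(X,\delta(X)/2)}. \tag{1.1}$$
This class contains all $A$ for which $|\nabla A|^2\delta\,dX$ is Carleson, and all their Carleson perturbations in the sense of [FKP].

The $L^p$ Dirichlet problem is *solvable* if $\|N_*u\|_{L^p(\sigma)}\le C\|f\|_{L^p(\sigma)}$ whenever $f\in C_c(E)$ and $u(X)=\int f\,d\omega^X$. Here $N_*u(x)$ is the supremum of $|u(Y)|$ over $|Y-x|<2\delta(Y)<2\operatorname{diam}E$.

Elliptic measure is *weak-$A_\infty$* if there are $C,\theta>0$ with $\omega^X(S)\le C(\sigma(S)/\sigma(B))^\theta\omega^X(2B)$ for all balls $B$ centered on $E$ of radius less than $\operatorname{diam}E$, all Borel $S\subset B\cap E$, and all $X\in\Omega\setminus4B$.

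A *chord-arc domain* is a uniform domain with exterior corkscrews and ADR boundary. An *$M$-chord-arc domain at $X$* is a chord-arc domain $D$, with constants at most $M$, such that
$$B(X,\delta(X)/M)\subset D\subset\Omega\cap B(X,M\delta(X)).$$
The set $\Omega$ has *interior big pieces of chord-arc domains* (IBPCAD) if, for some $M$, every $X\in\Omega$ with $\delta(X)<\operatorname{diam}E$ has such a domain with $\sigma(\partial D)\ge\delta(X)^n/M$.

### Previous results

* Hofmann and Martell [HM] proved that uniform rectifiability (UR) and the weak local John condition imply IBPCAD. The weak local John condition asks that each $X$ be joined by nontangential paths to a fixed proportion of the nearby boundary. With Azzam, Mourgoglou and Tolsa [AHMMT], they obtained Theorem 1 below **for the Laplacian, assuming interior corkscrews**. See [Ca] for a recent refinement of the connectivity condition.
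* Hofmann, Martell, Mayboroda, Toro and Zhao [HMMTZ] treated operators with $\delta|\nabla A|$ bounded and $|\nabla A|^2\delta\,dX$ Carleson, **assuming corkscrews and Harnack chains**. They showed that the $A_\infty$ property is then equivalent to UR.
* Without Harnack chains, UR had been deduced under the **stronger $L^1$ condition** that $|\nabla A|\,dX$ is Carleson, and for Carleson perturbations of such operators [AGMT, CHM]. The $L^1$ condition forces $A$ to converge along typical nontangential paths. The quadratic condition does not.

### New results

**Theorem 1.** *Let $A$ be weak DKP. The following are equivalent.*

(a) *The $L^p$ Dirichlet problem for $L$ is solvable for some $p<\infty$.*

(b) *Elliptic measure for $L$ is weak-$A_\infty$.*

(c) *$\Omega$ has IBPCAD.*

*If $\Omega$ has interior corkscrews, they are also equivalent to:*

(d) *$E$ is UR and $\Omega$ satisfies the weak local John condition.*

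Without corkscrews, (b) does not imply UR [HM, Appendix A]. Theorem 1 shows that (c) remains the right condition. To our knowledge this is new even for the Laplacian, as is the next theorem, whose hypothesis involves only one pole.

**Theorem 2.** *Let $A$ be weak DKP and let $X\in\Omega$, normalized so that $\delta(X)=1<\operatorname{diam}E$. Let $F\subset E\cap\overline B(X,M)$ be Borel with $\sigma(F)\ge1/M$.*

(a) *If $\omega^X\ge M^{-1}\sigma|_F$, there is an $M'$-chord-arc domain $D$ at $X$ with $\sigma(F\cap\partial D)\ge1/M'$.*

(b) *If $F\subset\partial D$ for an $M$-chord-arc domain $D$ at $X$, there is $F'\subset F$ with $\sigma(F')\ge1/M'$ and $\omega^X\ge\sigma|_{F'}/M'$.*

*The constant $M'$ depends only on $M$, $n$, and the ADR, ellipticity and Carleson constants.*

**Corollary 3.** *Let $A$ be weak DKP. Up to a $\sigma$-null set, $\{d\omega^X/d\sigma>0\}$ is the set of points of $E$ that are vertices of open truncated cones in the component of $\Omega$ containing $X$.*

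For the Laplacian, cone point theorems of this kind are due to McMillan and to Akman, Azzam and Mourgoglou [AAM].

**Theorem 4.** *Suppose that $\Omega$ has interior corkscrews and that (1.1) holds with $\alpha(X)$ replaced by the oscillation of $A$ on $B(X,\delta(X)/2)$. Suppose that, for every bounded solution $u$, the measure $|\nabla u|^2\delta\,dX$ is Carleson with norm at most $C\|u\|_\infty^2$. Then $E$ is UR.*

### Method

The integration by parts used in [HLMN, CHM] leaves an error that is linear in $|\nabla A|$. We replace it by an increment argument for the flux $A\nabla G\cdot\nabla G/|\nabla G|$ of the Green function.

Where $G$ is nearly linear, we lower a Lipschitz graph of slope $\varepsilon$ onto $E$. Either the graph touches $E$ in a big piece, or we find many smaller balls on which $G$ is nearly linear and the flux is larger by a factor $1+c\varepsilon$. The flux is bounded, so the second alternative can occur only boundedly many times. This gives flatness (Sections 3 and 4).

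Section 5 reduces weak DKP coefficients to smooth ones. Section 6 obtains connectivity from a union bound for diffusion paths. Section 7 builds the chord-arc domain by a random selection.

## 2. Preliminaries

We use the David–Christ dyadic cubes of $E$, with sides $\ell(Q)=2^{-k}$, normalized so that
$$E\cap B(x_Q,c\ell(Q))\subset Q\subset B_Q:=B(x_Q,\ell(Q)).$$
A *tree* with top $Q_*$ is a family of subcubes of $Q_*$ which contains, with each cube, all its ancestors up to $Q_*$. A family *packs* if its members inside any cube $R$ have total measure at most $C\sigma(R)$.

For large $\Theta$, call $Q$ *$\Theta$-flat* if there is a hyperplane $P$ such that each point of $E\cap\Theta B_Q$ is within $\ell(Q)/\Theta$ of $P$, and each point of $P\cap\Theta B_Q$ is within $\ell(Q)/\Theta$ of $E$.

Besides basic elliptic theory, we use the following facts.

**(F1)** $E$ is UR if and only if, for each $\Theta$, the cubes that are not $\Theta$-flat pack [DS, Theorem I.2.4].

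**(F2)** A family packs if every cube $R$ has a subset of measure at least $c\sigma(R)$ whose points lie in at most $N$ members contained in $R$ [DS, Lemma IV.1.12].

**(F3)** Let $x\in E$ and $r\lesssim\operatorname{diam}E$. Then $\omega^Y(B(x,2r))\ge c$ for $Y\in\Omega\cap\overline B(x,r)$. A solution in $\Omega\cap B(x,r)$ that is bounded by $1$ and vanishes on $E\cap B(x,r)$ is at most $C(|Y-x|/r)^{\alpha_0}$, where $\alpha_0>0$. See [HL, §2].

**(F4)** Let $u=G(X,\cdot)$ be the Green function, extended by zero. It solves the adjoint equation in $\Omega\setminus\{X\}$. For $x\in E$ and $10r\le\delta(X)\lesssim\operatorname{diam}E$,
$$\omega^X(B(x,r))\lesssim r^{n-1}\sup_{B(x,2r)}u\lesssim\omega^X(B(x,4r)).$$
These standard bounds follow from Caccioppoli's inequality, (F3) and the maximum principle.

Call $A$ *smooth DKP* if it is $C^\infty$ and $\delta(X)\sup_{B(X,\delta(X)/2)}|\nabla A|^2\,dX$ is Carleson. Then $\delta|\nabla A|$ is bounded.

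**(F5)** In a chord-arc domain, the elliptic measure of a smooth DKP operator is $A_\infty$ with respect to surface measure ([KP] and [DJ]; see [HMMTZ]).

**(F6)** Let $u\ge0$ be Lipschitz near $z$, with $u(z)=0$. Suppose $u$ is a positive solution of a constant coefficient equation in a ball whose boundary passes through $z$ with inner normal $\nu$. Then, for some $\lambda>0$, we have $u(X)=\lambda\nu\cdot(X-z)+o(|X-z|)$ in the half-space $\nu\cdot(X-z)\ge0$. This is Caffarelli's lemma [CS, Lemma 11.17]; the Lipschitz bound extends the nontangential expansion to the half-space.

Fix closed dyadic Whitney cubes $I$ of $\mathbb R^{n+1}\setminus E$ with $20\operatorname{diam}I\le\operatorname{dist}(I,E)\lesssim\operatorname{diam}I$, and an associated smooth partition of unity $\varphi_I$. For weak DKP $A$, put $A_0=\sum_I\varphi_I\langle A\rangle_I$ on $\Omega$. For $X\in I$, all cubes touching $I$ lie in $B(X,\delta(X)/2)$. Hence
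$$\sup_I\delta^2|\nabla A_0|^2+\langle|A-A_0|^2\rangle_I\lesssim\inf_I\alpha^2 .$$
It follows that
$$A_0\text{ is smooth DKP, and }|A-A_0|^2\,dX/\delta\text{ is Carleson.}\tag{2.1}$$

## 3. The flux increment

In this section $X=(x,t)\in\mathbb R^n\times\mathbb R$, $e=(0,1)$ and $B_r=B(0,r)$. The constants $c,C$ depend only on $n$ and ellipticity.

A triple $(z,r,p)$, with $p\in\mathbb R^{n+1}\setminus\{0\}$, is an *$\eta$-barrier* for $u$ if
$$u(X)\ge p\cdot(X-z)-\eta|p|r\quad\text{on }B(z,r).$$
Its *flux* is $A(Y)p\cdot p/|p|$, where $Y=z+rp/(4|p|)$.

**Proposition 5.** *There is $s>0$ such that, for every sufficiently small $\varepsilon>0$ and every $T$, there are $\eta\in(0,\varepsilon^2)$ and $K$ with the following property.*

*Let $\Sigma\subset\{|t|\le\eta\}$ be compact, and let every point of $B_1\cap\{t=0\}$ be within $\eta$ of $\Sigma$. Put*
$$\phi(x)=\max\Big\{-2\eta,\ \max_{(y,t)\in\Sigma}(t-\varepsilon|x-y|)\Big\},\qquad\Gamma=\operatorname{graph}\phi,\qquad D=B_1\cap\{t>\phi(x)\}.$$
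*Suppose that $(t-\phi)|\nabla A|\le\eta$ in $D$ and $\int_D|\nabla A|^2(t-\phi)\le\eta$. Let $u\ge0$ be continuous on $\overline B_1$, with $Lu=0$ in $D$ and $u\ge\lambda_0(t-\eta)$, where $\lambda_0A(e/2)e\cdot e=1$.*

*Then there is $S\subset\Gamma\cap B_{1/4}$ with $\mathcal H^n(S)\ge1/K$ such that either $S\subset\Sigma$, or the following holds. For each $X\in S$ there are $z\in\Sigma\cap\Gamma$ and $r>0$, with $|X-z|\le Kr\le1/10$, for which*

(i) *$\sup_{B(z,r)}u\ge Tr$, or*

(ii) *there is an $\varepsilon^3$-barrier $(z,r,p)$ with $|p/|p|-e|\le\varepsilon$ and flux at least $1+s\varepsilon/2$.*

**Proof.** We choose first $s$, then $\varepsilon\ll s$, then a dyadic number $r_0\le\varepsilon^4$, and finally $\eta$, small in terms of all of these.

Let $Z=\{y:(y,\phi(y))\in\Sigma\}$. The function $\phi$ is $\varepsilon$-Lipschitz, and $-2\eta\le\phi\le\eta$. For $|x|<1$, the maximum defining $\phi(x)$ is attained at a point of $\Sigma$. That point lies on $\Gamma$, by the Lipschitz bound. Thus
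$$\text{for }|x|<1\text{ there is }y\in Z\text{ with }\phi(y)=\phi(x)+\varepsilon|x-y|.\tag{3.1}$$
In particular, $|\nabla\phi|=\varepsilon$ a.e. on $\{|x|<1\}\setminus Z$.

Let $v$ solve $Lv=0$ in $D$ with boundary data $\lambda_0(t-\eta)_+$, and extend $v$ by zero below $\Gamma$. Then $0\le v\le u$, so it suffices to prove (i) or (ii) for $v$. Define a positive measure $\mu$ by
$$\int\Psi(y,\phi(y))\,d\mu(y)=-\int_DA\nabla v\cdot\nabla\Psi,\qquad\Psi\in\operatorname{Lip}_c(B_1).\tag{3.2}$$
As $\eta\to0$, we have $v-\lambda_0t_+\to0$ locally uniformly and $\mu\to dy$ weakly. By compactness, this convergence is uniform over all configurations.

**Step 1: the density of $\mu$ varies slowly.** The function $\tilde v(y,t)=v(y,t+\phi(y))$ solves an equation with matrix $\tilde A(y,t)=A(y,t+\phi(y))+O(\varepsilon)$. Let $H=H(x,r)$ be the upper half-ball centered at $(x,0)$, where $|x|\le1/2$ and $r\le1/4$. With $A_H=A(x,r+\phi(x))$, we have
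$$|\tilde A-A_H|\le C\varepsilon(1+\log(r/t))\quad\text{on }H.$$

Suppose that $|\tilde v-\lambda t|\le m\lambda r$ on $H$. Write $\tilde v-\lambda t=w_1+w_2$, where $w_1$ solves the homogeneous equation and $w_2\in W^{1,2}_0(H)$ solves
$$\operatorname{div}\tilde A\nabla w_2=-\lambda\operatorname{div}\big((\tilde A-A_H)e\big).$$
Then $|w_1|\le m\lambda r$, and Stampacchia's estimate gives $|w_2|\le C\varepsilon\lambda r$.

Fix a small $\theta$. If $\varepsilon$ is small, compactness shows that on $H(x,r/2)$ the function $w_1$ is within $\theta^2m\lambda r$ of a constant coefficient solution vanishing on $\{t=0\}$. So there is $\lambda'=(1+O(m))\lambda$ with
$$|\tilde v-\lambda't|\le(m/4+C\varepsilon/\theta)\,\lambda\theta r\quad\text{on }H(x,\theta r).$$
We iterate from $r=1/4$, with $m$ a fixed large multiple of $\varepsilon$, and then apply Caccioppoli's inequality. For $r\le1/8$ this gives $\lambda=\lambda(x,r)>0$ such that
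$$r^{-1}\sup_H|\tilde v-\lambda t|+\langle|\nabla\tilde v-\lambda e|^2\rangle_H^{1/2}\le C\varepsilon\lambda.\tag{3.3}$$

Put $k(x,r)=\lambda(x,r)A_He\cdot e$. By (3.3), $k$ changes by a factor $1+O(\varepsilon)$ when $r$ is halved or $x$ is moved by at most $r$. By (3.2) and (3.3), if $f$ is supported in $\{|y-x|\le r/2\}$, then
$$\Big|\int f\,d\mu-k(x,r)\int f\,dy\Big|\le C\varepsilon\,k(x,r)\,r^{n+1}\operatorname{Lip}f.$$

Let $Q_0=[-a,a)^n$, with $a=a(n)$ dyadic and $\operatorname{diam}Q_0\le1/100$. Apply the last inequality to a Whitney partition of unity of a cube $Q\subset Q_0$. The pieces of size $2^{-j}\ell(Q)$ have total measure at most $C2^{-j}|Q|$, and on them $k$ has changed by a factor $(1+O(\varepsilon))^{j+1}$. So the errors sum, and the same count shows that faces of cubes are $\mu$-null. Writing $k_Q=\mu(Q)/|Q|$, we obtain $k_Q=(1+O(\varepsilon))k(x,\ell(Q))$ for $x\in Q$, and
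$$\Big|\int_Qf\,(d\mu-k_Q\,dy)\Big|\le C\varepsilon\,k_Q\,\ell(Q)|Q|\operatorname{Lip}(f|_Q).\tag{3.4}$$

**Step 2: stopping time.** For small $\eta$, all dyadic cubes of side $r_0$ in $Q_0$ satisfy $|k_Q-1|\le\varepsilon^2$. Starting with these cubes, stop at the maximal dyadic cubes $R$ for which
$$k_R>1+s\varepsilon,\qquad\text{or}\qquad k_R<1-\varepsilon,\qquad\text{or}\qquad\ell(R)<s^2\operatorname{dist}(R,Z).$$
Call $R$ *high* in the first case, *low* in the second, and *far* otherwise.

*Claim: either $Z$ contains at least half of $\frac14Q_0$, or the high cubes have total measure greater than $s$.*

Suppose that both fail. Put $g=k_R-1$ on each stopping cube $R$. On the rest of $Q_0$ the measure $\mu$ is absolutely continuous, and we put $g=d\mu/dy-1$. Put $g=0$ outside $Q_0$.

Then $|g|\le C\varepsilon$ and $|\int g|\le\varepsilon^2$. Also $g\le s\varepsilon$ off the high cubes. Hence $\int|g|\le Cs\varepsilon$, which gives
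$$\int g^2\le Cs\varepsilon^2,\qquad\sum_{R\text{ high or low}}|R|\le Cs.\tag{3.5}$$

Fix a nonzero real radial function $\psi$ with $\hat\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$. Write $\psi_r=r^{-n}\psi(\cdot/r)$ and set
$$W(x,r)=r^{-1}\psi_r*\phi(x).$$
Define the *energy* of a set of pairs $(x,r)$ to be the integral of $|W|^2\,dx\,dr/r$ over it. Steps 3 and 4 give incompatible bounds for the energy of one set.

**Step 3: the lower bound.** Take a smooth cutoff $0\le\chi_0\le1$, supported in $\frac12Q_0$ and equal to $1$ on $\frac14Q_0$. By Plancherel's theorem and (3.1),
$$\iint|r^{-1}\psi_r*(\chi_0\phi)|^2\,\frac{dx\,dr}r=c\|\nabla(\chi_0\phi)\|_2^2\ge c\varepsilon^2 .$$
Scales $r\ge r_0$ contribute at most $C\eta^2/r_0^2$. For $r<r_0$, the function $r^{-1}\psi_r*(\chi_0\phi)-\chi_0W(\cdot,r)$ has $L^2$ norm at most $C\varepsilon r$. So $\frac12Q_0\times(0,r_0)$ has energy at least $c\varepsilon^2$.

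We remove two sets from this region. The first is the union of the boxes $3R\times(0,\ell(R))$ over high and low cubes. Each box has energy at most $C\varepsilon^2|R|$, by the Carleson estimate for the bounded function $\nabla\phi$. By (3.5), the total is at most $Cs\varepsilon^2$.

The second is $\{r<s\operatorname{dist}(x,Z)\}$. Let $J$ be a Whitney cube of $\mathbb R^n\setminus Z$ meeting $Q_0$. Near $2J$, the function $\phi$ is a maximum of cones with vertices in $Z$. Hence $D^2\phi\ge-C\varepsilon/\ell(J)$ there. Since $\phi$ is also $\varepsilon$-Lipschitz, the measure $|D^2\phi|$ gives $2J$ mass at most $C\varepsilon\ell(J)^{n-1}$. Cutting off $\phi-\langle\phi\rangle_J$ to $2J$ and using the vanishing moments of $\psi$, we get
$$\int_J|W(x,r)|\,dx\le C\varepsilon\frac r{\ell(J)}|J|.$$
As $|W|\le C\varepsilon$, the second set also has energy at most $Cs\varepsilon^2$.

For small $s$, the remaining set $\mathcal G\subset\frac12Q_0\times(0,r_0)$ therefore has energy at least $c\varepsilon^2$.

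Put $s_R=s$ for far cubes and $s_R=1$ for the other stopping cubes. By construction,
$$\ell(R)\le s_R\,(r+\operatorname{dist}(x,R))\quad\text{for }(x,r)\in\mathcal G\text{ and all stopping cubes }R.\tag{3.6}$$
In particular, $k(x,r)\approx1$ on $\mathcal G$. By Step 1, $\lambda(x,\rho)\le C\rho/r$ for $r\le\rho\le1/8$.

**Step 4: the upper bound.** Fix $(x,r)\in\mathcal G$. Let $\phi_{x,r}$ be the best affine $L^2$ approximation to $\phi$ on $B(x,r)\subset\mathbb R^n$, and let $r\beta(x,r)$ be its root mean square error. Let $\bar A$ be the mean of $A(y,t+\phi(y))$ on $H(x,r)$, and let $\gamma(x,r)$ be its root mean square oscillation there. Put
$$\beta^*=\sum_{j\ge0}2^{-j}\beta(x,2^jr),\qquad\gamma^*=\sum_{j\ge0,\ 2^jr\le1/8}2^{-j}\gamma(x,2^jr).$$
We apply Dorronsoro's theorem [Do] to $\beta$, using $|\phi|\le2\eta$ at scales above $1$. To $\gamma$ we apply the weighted Poincaré inequality $\gamma^2\le C\langle t^2|\nabla A(y,t+\phi(y))|^2\rangle_H$. This gives
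$$\iint_{\mathcal G}(\beta^*)^2\frac{dx\,dr}r\le C\varepsilon^2,\qquad\iint_{\mathcal G}(\gamma^*)^2\frac{dx\,dr}r\le C\eta.\tag{3.7}$$
Write $h=(\phi-\phi_{x,r})/r$ and $P(y)=(1+|y|)^{-n-3}$. Then
$$|h(y)|\le C\varepsilon(1+|y-x|/r),\qquad\int P_r(x-y)|h(y)|\,dy\le C\beta^*.\tag{3.8}$$

We now build a test function for (3.2). Use the coordinates $y$ and $w=t-\phi_{x,r}(y)$. Let $\Lambda(\xi)$ be the number with positive real part for which $e^{i\xi\cdot y-\Lambda(\xi)w}$ solves the equation with constant matrix $\bar A$. It is smooth and homogeneous of degree one, and $\operatorname{Re}\Lambda\approx|\Lambda|\approx|\xi|$. Define the solution
$$\Psi_0(y,w)=-(2\pi r)^{-n}\int\frac{\hat\psi(\xi)}{\Lambda(\xi)}\,e^{(i\xi\cdot(y-x)-\Lambda(\xi)w)/r}\,d\xi .$$
Then $\int\Psi_0(y,0)\,dy=0$ and $\partial_w\Psi_0(y,0)=r^{-1}\psi_r(y-x)$. For $w\ge-2r$ and all $j,m$,
$$|\nabla^j\Psi_0|\le C_{j,m}\,r^{-n-j}\big(1+(|y-x|+|w|)/r\big)^{-m}.$$

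Let $\Psi=\zeta\,\chi(w/r)\Psi_0$. Here $\chi$ is smooth, equals $1$ on $[-1,\infty)$, and vanishes on $(-\infty,-2]$. The fixed cutoff $\zeta$ is supported in $Q_0\times(-a,a)$ and equals $1$ on $\frac34Q_0\times(-a/2,a/2)$. By rapid decay, $\zeta$ contributes only errors $O(r)$ below. With $f(y)=\Psi(y,\phi(y))$ in the original coordinates, (3.2) gives
$$\int f\,d\mu=-\int_D(A-\bar A)\nabla v\cdot\nabla\Psi+\int_Dv\operatorname{div}(\bar A^T\nabla\Psi).$$

Consider the annulus of radius $2^jr$ about $(x,\phi(x))$. There $\nabla v$ has root mean square at most $C2^j$, by (3.3). The root mean square of $A-\bar A$ is at most $C\sum_{i\le j}\gamma(x,2^ir)$. So the first term on the right is $O(\gamma^*)$.

In the second term, apart from the effect of $\zeta$, the integrand is supported in the strip $-2r\le w\le-r$. In this strip, $v\ne0$ forces $|h(y)|>1$. Also $v\le Cr(1+|y-x|/r)^2$ there. Bounding the indicator of $\{|h|>1\}$ by $h^2$ and using (3.8), we obtain
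$$\Big|\int f\,d\mu\Big|\le C(\gamma^*+\varepsilon\beta^*+r).\tag{3.9}$$

On the other hand,
$$\int f\,d\mu=\int f\,dy+\int fg\,dy+\sum_R\int_Rf\,(d\mu-k_R\,dy).$$
Taylor's formula in $w$ and (3.8) give
$$\int f\,dy=W(x,r)+O(\varepsilon\beta^*+r),\qquad\int fg\,dy=\int\Psi_0(y,0)g(y)\,dy+O(\varepsilon\beta^*+r).$$
Choose $\tilde\psi$ of the same type as $\psi$, with Fourier transform equal to $1$ on $\operatorname{supp}\hat\psi$. The last integral is unchanged if $g$ is replaced by $\tilde\psi_r*g$. Its modulus is therefore at most $CP_r*|\tilde\psi_r*g|(x)$. The square integral of this function against $dx\,dr/r$ is at most $C\|g\|_2^2\le Cs\varepsilon^2$.

By (3.4) and (3.6), the sum over $R$ has modulus at most $C\varepsilon\,V(x,r)$, where
$$V(x,r)=\sum_R\frac{\ell(R)}r\int_RP_r(x-y)\,dy .$$
Apply Cauchy–Schwarz and substitute $x=y+rz$. By (3.6), only values of $r$ with $\ell(R)/r\le s_R(1+|z|)$ occur. Hence
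$$\iint_{\mathcal G}V^2\,\frac{dx\,dr}r\le C\sum_Rs_R^2|R|\int P(z)(1+|z|)^2dz\le Cs.$$

Combining these bounds with (3.7) and (3.9), we find that $\mathcal G$ has energy at most $C(s\varepsilon^2+\varepsilon^4+\eta+r_0^2)$. This contradicts Step 3 if $s$ is small. The Claim follows.

**Step 5: high cubes produce barriers.** If $Z$ contains half of $\frac14Q_0$, let $S$ be the part of $\Gamma$ over $Z\cap Q_0$. Otherwise let $S$ be the part over the high cubes.

It suffices to prove the following for some large $j$, with $r_0\le j^{-4}$ and $\eta$ sufficiently small. For each high cube $R$, (i) or (ii) holds with some $z$ within $j\ell(R)$ of $X_R=(x_R,\phi(x_R))$ and some $r\in[\ell(R)/j,\,j\ell(R)]$. Here $x_R$ is the center of $R$. We can then take $K=2j^2$.

Suppose this fails for all large $j$. Translate $X_R$ to $0$, rescale so that $\ell(R)=1$, and divide $v$ by the original $\ell(R)$. All ancestors of $R$ have $k\approx1$, and the parent of $R$ was not stopped. Along a subsequence we obtain limits, denoted by the same letters:

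* an $\varepsilon$-Lipschitz function $\phi$ on $\mathbb R^n$, with graph $\Gamma$ and epigraph $D$;
* a nonempty closed set $Z$ and a constant matrix $A$;
* a solution $v\ge0$ in $D$, zero elsewhere, with $v\le C(1+|X|)$ and $\mu(\overline R)\ge1+s\varepsilon$.

By (3.1), each $Y=(x,\phi(x))\in\Gamma$ is of at least one of two kinds. For the *first kind*, there is $y\in Z$ with $\phi(y)=\phi(x)+\varepsilon|x-y|$. For the *second kind*, there is a unit vector $\vartheta$ with $\phi(x+\rho\vartheta)=\phi(x)+\varepsilon\rho$ for all $\rho>0$.

We first show that
$$v(X+H)\ge v(X)\quad\text{whenever }H=(H',H_{n+1}),\ H_{n+1}\ge\varepsilon|H'|.\tag{3.10}$$
The function $(v-v(\cdot+H))_+$ is a subsolution in $D$ that vanishes on $\Gamma$. By Hölder continuity, it is $o(\sup_{B_{2\rho}}v)$ on $\partial B_\rho$ as $\rho\to\infty$. The Carleson estimate and the boundary Harnack principle then bound it by $o(1)v$ in $B_{\rho/2}$. This proves (3.10). Consequently $|\nabla_xv|\le\varepsilon\partial_tv$ and $\partial_tv>0$ in $D$.

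Let $q(p)=Ap\cdot p/|p|$ and $b=\nabla q(e)$. Then $b\cdot e=q(e)\approx1$, and by homogeneity
$$q(p)=(1+O(\varepsilon^2))\,b\cdot p\quad\text{if }|p'|\le\varepsilon p_{n+1}.\tag{3.11}$$
Put $m=\sup_Db\cdot\nabla v$. Each level set $\{v=\tau\}$ is an $\varepsilon$-Lipschitz graph, and the Riesz measure of $(v-\tau)_+$ is $q(\nabla v)\,d\mathcal H^n$ on that graph. Letting $\tau\to0$ gives $\mu\le(1+C\varepsilon^2)m\,dy$. Therefore
$$m\ge1+s\varepsilon-C\varepsilon^2.\tag{3.12}$$

Choose $Y_i\in\Gamma$ and $\rho_i>0$ with $b\cdot\nabla v(Y_i+\rho_ib)\to m$.

If $m<\infty$, then $v$ is Lipschitz, and a subsequence of $v(Y_i+\rho_i\,\cdot)/\rho_i$ converges to a solution $\bar v$ in a Lipschitz epigraph. The solution $b\cdot\nabla\bar v$ attains its maximum $m$ at the interior point $b$, so it is constant. Thus $D^2\bar v$ is constant along rays in direction $b$. It tends to zero along them, by interior estimates. Hence $\bar v=(p\cdot X)_+$ with $b\cdot p=m$, and in particular
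$$v(Y_i+\rho_ib)/\rho_i\to m.\tag{3.13}$$
If $m=\infty$, then (3.13) follows from the interior gradient estimate.

*Suppose that infinitely many $Y_i$ are of the first kind.* Let $z_i$ be the corresponding points of $\Gamma$ over $Z$. By (3.10), $v(z_i+\cdot)\ge v(Y_i+\cdot)$. For large $i$, we get (i) at $(z_i,\rho_i)$ if $m=\infty$. If $m<\infty$, we get (ii), by (3.11) and (3.12).

*Suppose instead that $Y_i=(x_i,\phi(x_i))$ is of the second kind for all large $i$.* Apply the Lipschitz bound from points far out on the ray. This gives $\phi(y)\ge\phi(x_i)+\varepsilon\vartheta_i\cdot(y-x_i)$. So $D$ lies in the half-space where $l_i(X):=(-\varepsilon\vartheta_i,1)\cdot(X-Y_i)$ is positive.

In this half-space $v$ is a subsolution of linear growth, so $\lambda_i=\sup v/l_i$ is finite. We claim that the nonnegative supersolution $\lambda_il_i-v$ is $o(|X|)$ at infinity. Otherwise, by Hölder continuity, it is at least $c'\rho$ on a ball of radius $c'\rho$ in $B(Y_i,\rho)$, for arbitrarily large $\rho$. A Hopf barrier then gives $\lambda_il_i-v\ge c''l_i$ throughout the half-space, contrary to the definition of $\lambda_i$.

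It follows that $v(\rho X)/\rho\to(p\cdot X)_+$ as $\rho\to\infty$, where $p=\lambda_i\nabla l_i$. In particular, $p$ does not depend on $i$. Since $v\le\lambda_il_i$ in $D$, (3.13) gives $b\cdot p\ge m$. So (ii) holds at any point of $\Gamma$ over $Z$, with a sufficiently large radius.

In each case the inequalities in (i) or (ii) can be arranged with room to spare. They therefore pass to the approximating configurations for large $j$. This is a contradiction. ∎

## 4. Linear growth implies flatness

**Theorem 6.** *Let $A$ be smooth DKP on $\mathbb R^{n+1}\setminus E$, and let $\mathcal T$ be a tree with top $Q_*$. Let $u\ge0$ be continuous on $2B_{Q_*}$, zero on $E$, and a solution off $E$. Suppose that*
$$\ell(Q)/M\le\sup_{2B_Q}u\le M\ell(Q)\qquad(Q\in\mathcal T).$$
*Then, for every $\Theta$, the cubes of $\mathcal T$ that are not $\Theta$-flat pack. The packing constant depends only on $M$, $\Theta$ and the structural constants.*

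Call these cubes *bad*. The hypotheses pass to subtrees, so it suffices to bound the total measure of the bad cubes by $C\sigma(Q_*)$.

### 4.1. Reduction to small oscillation

Let $a_Q$ be the supremum of $\delta|\nabla A|$ on $2B_Q\cap\{\delta\ge\ell(Q)/4\}$. Then $\sum_{Q\subset Q_*}a_Q^2\sigma(Q)\le C\sigma(Q_*)$.

Let $\kappa>0$ be a small number, chosen below. Mark $Q_*$, and mark each $Q$ for which $\lfloor\kappa^{-2}\sum_{Q\subset R\subset Q_*}a_R^2\rfloor$ differs from its value at the parent of $Q$. A point $x$ lies in at most $1+\kappa^{-2}\sum_{x\in R\subset Q_*}a_R^2$ marked cubes. So the marked cubes have total measure at most $C_\kappa\sigma(Q_*)$.

The unmarked cubes of $\mathcal T$ form trees whose tops are children of marked cubes. Treating these trees separately, we may assume that $\sum_{x\in Q\in\mathcal T}a_Q^2\le\kappa^2$ for all $x$.

Define the $1$-Lipschitz function
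$$d(X)=\inf_{Q\in\mathcal T}\big(|X-x_Q|+\ell(Q)\big)\ge\delta(X).$$
If $d(X)<r\le\ell(Q_*)$, then passing to an ancestor gives $Q\in\mathcal T$ with $r\le\ell(Q)<2r$ and $X\in2B_Q$. Hence
$$u(X)\le2Md(X),\qquad\sup_{B(X,8r)}u\ge r/M\qquad\text{if }d(X)<r\le\ell(Q_*).\tag{4.1}$$

Call a ball *admissible* if it is centered on $E$ and has radius $r\le\ell(Q_*)$. Let $U=\{d<2\delta\}\cap\{d<\ell(Q_*)\}$. Each $X\in U$ lies in $2B_Q\cap\{\delta\ge\ell(Q)/4\}$ for some $Q\in\mathcal T$. So, for admissible $B$,
$$\delta|\nabla A|\le\kappa\ \text{ on }U,\qquad\int_{U\cap B}|\nabla A|^2\delta\le C\kappa^2r^n.\tag{4.2}$$

### 4.2. Good balls

An admissible ball $B$ of radius $r$ is *$N$-good* if $E\cap B$ has a subset of measure at least $r^n/N$ whose points lie in at most $N$ bad cubes of side at most $r$. By (F2), it suffices to show that all admissible balls are $N$-good for a single $N$.

A ball containing a good ball of comparable radius is good, with a worse constant. Also, a cube of $\mathcal T$ containing $x$ has side at least $d(x)/2$. Hence
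$$B(z,r)\text{ is }N(\theta)\text{-good if }d\ge\theta r\text{ somewhere on }E\cap B(z,0.9r).\tag{4.3}$$

**Lemma 7.** *Let $B$ be admissible with radius $r$, let $\Gamma$ be a $1$-Lipschitz graph, and let $S\subset\Gamma\cap B$ satisfy $\mathcal H^n(S)\ge r^n/N$. Suppose that each point of $S$ lies in $E$, or lies in $NB'$ for some $N$-good ball $B'\subset B$. Then $B$ is $N'$-good, with $N'=N'(N,\Theta)$.*

**Proof.** Let $\mathcal F$ consist of the bad cubes meeting $B$ with $\ell(Q)\le r$ and $\operatorname{dist}(Q,\Gamma)\le(N+1)\ell(Q)$. We claim that $\sum_{\mathcal F}\sigma(Q)\le Cr^n$. Fix $\theta\ll1/\Theta$ and distinguish three cases.

1. Some $y\in E\cap2\Theta B_Q$ has $\operatorname{dist}(y,\Gamma)>\theta\ell(Q)$. Then $\operatorname{dist}(\cdot,\Gamma)\approx\ell(Q)$ on $E\cap B(y,\theta\ell(Q)/2)$. These sets have bounded overlap and measure comparable to $\sigma(Q)$.
2. Some $y\in\Gamma\cap2\Theta B_Q$ has $\delta(y)>\theta\ell(Q)$. The same argument applies with $E$ and $\Gamma$ interchanged.
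3. Otherwise, since $Q$ is bad, $\Gamma$ itself fails to be flat near $Q$ at scale $\ell(Q)$. These cubes are controlled by (F1) for $\Gamma$.

This proves the claim.

If half of $S$ lies in $E$, let $S'=S\cap E$. Otherwise, Vitali's lemma gives disjoint $N$-good balls $B_i'\subset B$ such that $NB_i'$ meets $\Gamma$ and $\sum r(B_i')^n\gtrsim r^n$. In that case let $S'$ be the union of the subsets that make them good.

In both cases $\sigma(S')\gtrsim r^n$. Each point of $S'$ lies in at most $N$ bad cubes of side at most $r$ that are not in $\mathcal F$. Chebyshev's inequality finishes the proof. ∎

### 4.3. Plates

An *$\eta$-plate* is an $\eta$-barrier $(z,r,p)$ for $u$ with the following additional properties:

* $z\in E$ and $r\le\ell(Q_*)/2$;
* $d\le\delta+\eta r$ on $B(z,r)$;
* each point of the disc $B(z,r)\cap\{p\cdot(X-z)=0\}$ is within $\eta r$ of $E$.

We identify a plate with its ball when discussing inclusion and goodness. By (4.1), plates with small $\eta$ have flux at most $CM$.

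**Lemma 8.** *There is $\tau_0=c/M$ with the following property. For small $\varepsilon$ and any $\eta>0$, there is $\kappa_0>0$ such that the following holds when $\kappa\le\kappa_0$. Let $B(z,r)$ be admissible, with $d\le\kappa_0r$ on $E\cap B(z,0.9r)$.*

(a) *$B(z,r)$ contains an $\eta$-plate of radius at least $\kappa_0r$ and flux at least $\tau_0$.*

(b) *If $(z,r,p)$ is an $\varepsilon^2$-barrier of flux $\tau\ge\tau_0$, then $B(z,r)$ contains an $\eta$-plate of radius at least $\kappa_0r$ and flux at least $(1-C\varepsilon^2)\tau$.*

*Here $c$ and $C$ depend only on $n$ and ellipticity.*

**Proof.** Normalize $z=0$ and $r=1$, and take a sequence of counterexamples with $\kappa_0\to0$. On $B_{0.4}$ we have $d\le\delta+\kappa_0$. By (4.1) and (4.2), a subsequence converges there to a closed set $E\ni0$, a matrix $A$ that is locally constant off $E$, and a function $u$ that solves the equation off $E$. The limit satisfies
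$$0\le u\le2M\delta,\qquad\sup_{B_{1/10}}u\ge1/(80M).$$
In particular, $u$ is Lipschitz on $B_{0.3}$.

Suppose that $u>0$ on a ball touching $E$ at a point $z'\in B_{1/4}$. By (F6), $u(X)=p'\cdot(X-z')+o(|X-z'|)$ on the tangent half-space. So $(z',\rho,p')$ is an $(\eta/2)$-barrier for small $\rho$. Each point of its disc is within $\eta\rho/2$ of $E$. Otherwise Harnack's inequality would give $u\gtrsim\eta\rho|p'|$ at that point, whereas $u=o(\rho)$ there.

This yields $\eta$-plates in the approximating configurations. Their fluxes converge to $Ap'\cdot p'/|p'|$, with $A$ evaluated on the touching ball. It remains to find a touching ball with enough flux.

(a) Take $X\in\overline B_{1/10}$ with $u(X)\ge1/(80M)$, and use the ball $B(X,\delta(X))$. Hopf's lemma gives $|p'|\ge c/M$.

(b) Rotate so that $p=|p|e$. Put $O=B_{1/4}\cap\{t>-1/16\}$ and
$$h(X)=|p|\big(t+\varepsilon^2\mathcal P(X)\big),\qquad\mathcal P(X)=4\big(8|X+e/8|\big)^{-\gamma}-3 .$$
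Choose $\gamma\ge1$ so large that $\mathcal P$ is a strict subsolution for every constant matrix with the given ellipticity.

We have $\mathcal P(0)=1$, and $\mathcal P\le-1$ on the spherical part of $\partial O$. On the flat part, $h<0$. Thus $h\le u$ on $\partial O$, while $h(0)>0=u(0)$. So $h-u$ has a positive maximum at some $z'\in O$. Since $h$ is a strict subsolution, $z'\in E$.

Now $u\ge h-h(z')$ on $\overline O$. This provides a touching ball at $z'$. It also shows that $p'$ is a multiple, by a factor at least $1$, of $\nabla h(z')=p+O(\varepsilon^2|p|)$.

Finally, $u>0$ on the vertical segment above $z'$ in $\overline O$. At its upper end $h>0$, so $t>\varepsilon^2$ there. Also $u>0$ on $B_{0.4}\cap\{t>\varepsilon^2\}$. Hence the touching ball is connected to $e/4$ off $E$, and $A=A(e/4)$ on it. This proves the flux bound. ∎

### 4.4. Proof of Theorem 6

Fix $\varepsilon\ll s$. Take $\eta$ and $K$ from Proposition 5 with $T=4M/\tau_0$. From now on, "plate" means $(\eta/6)$-plate. Take the corresponding $\kappa_0$ from Lemma 8, and choose $\kappa\le\kappa_0$ with $\kappa\ll\eta$. We prove:

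> Let $\tau\ge\tau_0$. If all plates of flux at least $(1+s\varepsilon/4)\tau$ are $N$-good, then all plates of flux $\tau$ are $N'$-good, with $N'$ independent of $\tau$.

No plate has flux above $CM$. So boundedly many applications show that all plates of flux at least $\tau_0$ are uniformly good. By (4.3) and Lemma 8(a), all admissible balls are then uniformly good, which proves the theorem.

Normalize a plate of flux $\tau$ to be $(0,2,|p|e)$, and put
$$\Sigma=\{X\in\overline B_2:\ |t|\le\eta,\ \delta(X)\le d(X)/2\}.$$
Define $\phi,\Gamma,D$ as in Proposition 5. The plate conditions give $d\le\eta$ on $\Sigma$, and $\phi>-\eta$ for $|x|<3/2$. They also show that $E\cap B_{3/2}$ lies on or below $\Gamma$, and that $B_1\cap\{t>\eta\}\subset U$. Hence $D\subset U$, and $t-\phi\le C\delta$ on $D$.

By (4.2), Proposition 5 applies to $u/\tau$ and gives a set $S$. For $X\in S$, take the associated $z$ and $r$. If $S\subset\Sigma$, take $z=X$ and $r=0$. Let $z^*$ be a point of $E$ nearest to $z$. Then $|z-z^*|\le d(z)/2\le d(z^*)$. There are three cases.

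1. If $d(z)=r=0$, then $X\in E$.
2. If $d(z)>0$ and $d(z)\ge\varepsilon^3r$, then $B(z^*,d(z))$ is good by (4.3). A bounded dilate of this ball contains $X$.
3. Suppose $d(z)<\varepsilon^3r$. Alternative (i) would give $2M(d(z)+r)\ge4Mr$ by (4.1), which is false. So (ii) holds. Then $B(z^*,r/2)$ carries an $\varepsilon^2$-barrier for $u$ of flux at least $(1-C\eta)(1+s\varepsilon/2)\tau$. Either (4.3) applies to this ball with $\theta=\kappa_0$, or Lemma 8(b) gives a plate in it of comparable radius and flux at least $(1+s\varepsilon/4)\tau$. In both cases the ball is good, and a bounded dilate of it contains $X$.

Lemma 7 now shows that the original plate is $N'$-good. ∎

## 5. Perturbation at a single pole

In Sections 5–7 the pole is $0$, and $\delta(0)=1<\operatorname{diam}E$. Write $\omega=\omega^0$. Call a compact set $F\subset E\cap\overline B(0,M)$ *$M$-visible* for $L$ if $\sigma(F)\ge1/M$ and $\omega\ge\sigma|_F/M$.

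After shrinking $F$ and enlarging $M$ by controlled amounts, we may also assume
$$r^n/M\le\omega(B(x,r))\le Mr^n\qquad(x\in F,\ 0<r\le1).\tag{5.1}$$
Indeed, the points where $\sup_{r\le1}r^{-n}\omega(B(x,r))>1/\theta$ have $\sigma$-measure at most $C\theta$. By Besicovitch's theorem, the points of $F$ where $\sigma(F\cap B(x,r))<\theta r^n$ for some $r\le1$ have measure at most $C\theta M^n$. Remove both sets and take a compact subset.

**Lemma 9.** *Let $A_1,A_2$ be elliptic, with $|A_1-A_2|^2dX/\delta$ Carleson. Suppose that $\delta|\nabla A_i|\le C$ for at least one $i$. Then every set that is $M$-visible for $L_1$ contains a set that is $M'$-visible for $L_2$.*

**Proof.** Assume (5.1) for $\omega_1$. By the Lebesgue decomposition of $\omega_2$, it suffices to prove that $\omega_2(F')\ge c$ for every compact $F'\subset F$ with $\sigma(F')\ge\sigma(F)/4$.

Work in the component of $\Omega$ containing $0$. Let $B=B(0,1/4)$, and put
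$$h(Y)=\omega_1^Y(F'),\qquad g(Y)=\langle G_1(\cdot,Y)\rangle_B .$$
By (F4) and (5.1), $g\lesssim\min(1,\operatorname{dist}(\cdot,F))$. By (F3), $h\lesssim(\delta/\operatorname{dist}(\cdot,F))^{\alpha_0}$. Comparison with the fundamental solution gives $h\lesssim(1+|Y|)^{1-n}$. For a large fixed $m$, it follows that $h^mg\lesssim\delta\,(1+|Y|)^{-n-1}$. Therefore
$$J:=\int h^mg\,|A_1-A_2|^2\delta^{-2}\le C.$$

Let $f\in\operatorname{Lip}_c(E)$ satisfy $1_{F'}\le f\le1$, and let $v$ be the $L_2$-solution with data $f$. For $0<\tau<1$, set $w=\log(\tau+(1-\tau)v)\le0$. Then $h^mw\to0$ at $E$ and at infinity. Since $v$ has finite energy, $\mathcal I:=\int gh^m|\nabla w|^2$ is finite.

For small $a>0$, the function $\varphi=(g-a)_+$ has compact support in $\Omega$. There is a probability measure $\pi_a$ on $\{g=a\}$ such that, for continuous $V\in W^{1,2}_{\rm loc}$,
$$\int A_1\nabla V\cdot\nabla\varphi=\langle V\rangle_B-\int V\,d\pi_a.\tag{5.2}$$
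Taking $V=h^2$ gives $\int\varphi|\nabla h|^2\le C$.

Test $L_1h=0$ with $mh^{m-1}w\varphi$, and test $L_2e^w=0$ with $h^me^{-w}\varphi$. This yields
$$\begin{aligned}\int A_1\nabla(h^mw)\cdot\nabla\varphi={}&\int\varphi h^mA_2\nabla w\cdot\nabla w-m(m-1)\int\varphi h^{m-2}w\,A_1\nabla h\cdot\nabla h\\&-m\int\varphi h^{m-1}\big(A_1\nabla h\cdot\nabla w+A_2\nabla w\cdot\nabla h\big)\\&+\int h^m(A_1-A_2)\nabla w\cdot\nabla\varphi .\end{aligned}$$
The second term is nonnegative because $w\le0$. Apply Young's inequality to the third term, use (5.2), and let $a\to0$. We obtain
$$\langle h^mw\rangle_B\ge c\,\mathcal I-C-\int h^m|A_1-A_2||\nabla w||\nabla g|.$$

The last integral is at most $C\sqrt{\mathcal IJ}$. If $\delta|\nabla A_1|\le C$, this follows from $|\nabla g|\lesssim g/\delta$. If $\delta|\nabla A_2|\le C$, apply Cauchy–Schwarz on each Whitney cube $I$, using Harnack's inequality for $g$ and $h$ and the estimates
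$$\sup_I|\nabla w|^2\lesssim\langle|\nabla w|^2\rangle_{2I},\qquad\langle|\nabla g|^2\rangle_I\lesssim\inf_I(g/\delta)^2.$$

Thus $\langle h^mw\rangle_B\ge-C$. Since $h\ge c$ on $B$, Harnack's inequality gives $\tau+v(0)\ge c$. Let $\tau\to0$ and $f\downarrow1_{F'}$. ∎

## 6. Nontangential access

Let $A$ be smooth DKP, and let $F$ be $M$-visible and satisfy (5.1). Extend $A$ by the identity and $G(0,\cdot)$ by zero outside $\Omega$. By (F4), Theorem 6 applies, with matrix $A^T$, to the trees of small cubes meeting $F$. Hence, for every $\Theta$,
$$\sum\big\{\sigma(Q):\ Q\cap F\ne\emptyset,\ \ell(Q)\le1,\ Q\text{ not }\Theta\text{-flat}\big\}\le C(\Theta).\tag{6.1}$$

Call $x\in F$ *$N$-accessible* if there are points $Y_0=0,Y_1,Y_2,\dots$ such that, for each $k$, the points $Y_k$ and $Y_{k+1}$ lie in a compact connected subset of
$$\overline B(x,N2^{-k})\cap\{\delta\ge2^{-k}/N\}.$$
The set of all such pairs $(x,(Y_k))$ is compact. So the $N$-accessible points form a compact set $F_1$, and we may choose $Y_k(x)$ as Borel functions on $F_1$.

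**Proposition 10.** *For a controlled $N$, we have $\sigma(F_1)\ge c$.*

**Proof.** Let $X_t$ be the diffusion generated by $\operatorname{div}A\nabla$, started at $0$ and stopped at its exit time $T$. Its exit distribution on $E$ is $\omega$.

Choose $\eta>0$ so that $\omega^Y(F)\le\omega(F)/4$ whenever $\delta(Y)\le\eta\operatorname{dist}(Y,F)$ or $|Y|\ge1/\eta$. By the strong Markov property, with probability at least $\frac34\omega(F)$ the path ends in $F$ without visiting such a point.

Fix $\Theta\gg1/\eta$. Let $Q$ be a cube in (6.1) with $K\ell(Q)\le1$. By (F3), the path enters $2B_Q$ with probability at most $C\omega(4B_Q)\le C\sigma(Q)$. After entering, it leaves $KB_Q$ with conditional probability at most $CK^{-\alpha_0}$. By (6.1), we can fix $K$ so large that the probability of this happening for some such $Q$ is at most $\omega(F)/4$.

The remaining paths ending in $F$ have probability at least $\omega(F)/2$. We show that their endpoints are accessible. Then $\omega(F_1)\ge c$, and (5.1) gives $\sigma(F_1)\ge c$.

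Fix such a path, with endpoint $x$. The function $\rho(t)=\operatorname{diam}X_{[t,T]}$ is continuous and decreases to zero, and $1\le\rho(0)\le2/\eta$. Put $\lambda=\eta^2/(100K)$ and
$$\Pi=\{(t,r):\ t<T,\ \delta(X_t)\le r\le\lambda\rho(t)\}.$$
For $(t,r)\in\Pi$, there is a cube $Q$ meeting $F$ with $r/\eta\le\ell(Q)<2r/\eta$ and $X_t\in2B_Q$. We have $K\ell(Q)\le1$ and $2K\ell(Q)<\rho(t)$. So the path later leaves $KB_Q$, and $Q$ must be $\Theta$-flat.

Thus, in $B(X_t,100r)$, the set $E$ and some hyperplane $P$ are within $r/1000$ of each other. Call the two components of
$$\{Y\in B(X_t,3r):\operatorname{dist}(Y,P)>r/2\}$$
the *sides* at $(t,r)$. Each side meets exactly one side at any sufficiently near point of $\Pi$. The sides therefore form a two-sheeted covering of $\Pi$.

On the edge $r=\delta(X_t)$, select the side containing $X_t$. This selection is continuous. Since $\Pi$ deformation retracts onto this edge, the selection extends continuously to $\Pi$.

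Let $V_t$ be the selected side at $(t,\lambda\rho(t))$ if this pair is in $\Pi$. Otherwise let $V_t=B(X_t,\lambda\rho(t)/2)$. Then $V_t$ is open and connected, $0\in V_0$, and
$$V_t\subset B(x,2\rho(t))\cap\{\delta\ge\lambda\rho(t)/3\}.$$
Moreover, $V_{t'}$ meets $V_t$ whenever $t'$ is near $t$. So the union of the sets $V_t$ over any time interval is open and connected.

Choose times $t_k$, with $t_0=0$, such that $\rho(t_k)=2^{-k}\rho(0)$. Any points $Y_k\in V_{t_k}$, with $Y_0=0$, show that $x$ is $N$-accessible for some $N=N(\eta,\lambda)$. ∎

## 7. The chord-arc domain

**Proposition 11.** *In the setting of Section 6, there is an $M'$-chord-arc domain $D$ at $0$ with $\partial D\cap E\subset F$ and $\sigma(\partial D)\ge1/M'$.*

**Proof.** Choose constants $N\ll N_1\ll\Theta$. Let $Q_k(x)$ be the cube of side $2^{-k}$ containing $x$. Call a cube *singular* if it meets $F_1$, has side at most $1$, and is not $\Theta$-flat. By (6.1), there is $N_0$ such that at least half of $F_1$ consists of points lying in at most $N_0$ of the balls $3B_Q$ with $Q$ singular.

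**Random selection.** For a singular cube $Q$ of side $2^{-k}$, at most $C(N)$ Whitney cubes can contain a point $Y_k(x)$ with $x\in F_1\cap3B_Q$. Choose one of them, $J_Q$, uniformly at random, independently for different $Q$.

Keep a point $x$ in the above half of $F_1$ if $Y_k(x)\in J_Q$ for every $k$ and every singular $Q$ of side $2^{-k}$ with $x\in3B_Q$. Each such point is kept with probability at least $C(N)^{-N_0}$. By Fubini's theorem, some choice keeps a compact set $F_2$ with $\sigma(F_2)\ge c$.

We claim that, for $x,y\in F_2$ with $|x-y|\le2^{-k}$,
$$\delta\ge2^{-k}/(2N)\quad\text{on the segment }[Y_k(x),Y_k(y)].\tag{7.1}$$
This is trivial for $k=0$. If $Q_k(x)$ is singular, both points lie in one Whitney cube, and (7.1) follows. Otherwise, by induction, they are connected through $Y_{k-1}(x)$ and $Y_{k-1}(y)$ within $B(x,CN2^{-k})\cap\{\delta\ge2^{-k}/N\}$. This set misses the hyperplane of the flat cube $Q_k(x)$. So both points lie on the same side of it, and (7.1) follows from flatness.

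**Definition of $D$.** For $x\in F_2$ and $k\ge0$, let $U_k(x)$ be the component of $B(x,N_12^{-k})\cap\{\delta>2^{-k}/N_1\}$ containing $Y_k(x)$. It contains $Y_{k+1}(x)$. By (7.1), it also contains $Y_k(y)$ for $y\in F_2$ with $|x-y|\le2^{-k}$. Therefore consecutive sets in the chain
$$U_k(x),U_{k-1}(x),\dots,U_i(x),U_i(y),\dots,U_j(y)\tag{7.2}$$
intersect. Here $i\le\min(j,k)$ is the largest nonnegative index such that $i=0$ or $|x-y|\le2^{-i}$. Since $\Theta\gg N_1$, this has the following consequence.

> **(S)** Suppose that $Q_k(x)$ is $\Theta$-flat, $|j-k|\le C(N_1)$ and $|x-y|\le C(N_1)2^{-k}$. Then $U_k(x)$ and $U_j(y)$ lie on the same side of the hyperplane of $Q_k(x)$. So do the Whitney cubes meeting them, and the neighbors of those cubes.

Let $\mathcal W$ be the family of Whitney cubes that meet some $U_k(x)$. Let $I^*$ be the interior of $(1+\tau)I$, for a fixed small dyadic $\tau$, and put
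$$D=\bigcup_{I\in\mathcal W}I^*.$$
Then $D$ is connected and $B(0,c)\subset D\subset\Omega\cap B(0,C)$. Since $\operatorname{dist}(\cdot,F_2)\approx\delta$ on $D$, we have $\partial D\cap E=F_2$.

**Uniformity.** Let $X\in I^*$ and $Y\in J^*$, with $I,J\in\mathcal W$. If $I$ and $J$ touch, join $X$ to $Y$ within $I^*\cup J^*$. Otherwise $|X-Y|\gtrsim\ell(I)+\ell(J)$. Then (7.2) gives a chain of touching cubes of $\mathcal W$ from $I$ to $J$, with boundedly many cubes of each size. The sizes increase geometrically to $2^{-i}\lesssim|X-Y|$ and then decrease geometrically. The polygon through the centers is a uniform curve.

**Exterior corkscrews.** Let $x\in F_2$. Among any $N_0+1$ consecutive generations, some $Q_k(x)$ is $\Theta$-flat. Reflect $Y_k(x)$ in its hyperplane. By (S), a Whitney cube containing the reflected point is not in $\mathcal W$, so its middle half misses $\overline D$. This gives exterior corkscrews at $x$ at all scales.

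Now let $z\in\partial D\setminus E$. The cubes $I^*$, $I\in\mathcal W$, whose closures contain $z$ intersect pairwise. Being boxes, they have a common point $w$. For small $t>0$, the point $z+t(z-w)$ lies outside $\overline D$. Near $z$, the set $\overline D$ is a union of cubes from a grid of mesh comparable to $\delta(z)$. So $z$ belongs to a grid cube whose interior misses $\overline D$.

This gives corkscrews at scales $r\lesssim\delta(z)$. At larger scales, $B(z,r/2)$ meets $F_2$ and the previous case applies.

**Ahlfors regularity.** The lower bound follows from the interior and exterior corkscrews.

For the upper bound, note that $\partial D\setminus E$ is covered by the sets $\partial I^*$ for which $I\in\mathcal W$ touches some Whitney cube $J\notin\mathcal W$. It suffices to prove $\sum\ell(I)^n\lesssim r^n$, summing over such cubes in a ball of radius $r$ centered on $F_2$.

Let $I$ meet $U_k(x)$. Let $X_J$ be the center of $J$, and let $\hat y$ be a point of $E$ nearest to $X_J$. We claim that at least one of the following holds:

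1. $\ell(J)>1$;
2. $Q_k(x)$ is singular;
3. $B(\hat y,\ell(J))\cap F_2=\emptyset$.

If not, take $y\in F_2\cap B(\hat y,\ell(J))$ and write $\ell(J)=2^{-j}$. By (S), $X_J$ and $Y_j(y)$ lie on the same side of the hyperplane of $Q_k(x)$. The segment joining them lies in $B(y,CN2^{-j})\cap\{\delta\ge2^{-j}/(2N)\}$. Hence $X_J\in U_j(y)$, contradicting $J\notin\mathcal W$.

There are boundedly many cubes of type 1. For type 2, every point of $E$ lies in at most $N_0$ singular cubes that meet $F_2$. For type 3, we have $\operatorname{dist}(\cdot,F_2)\approx\ell(J)$ on $E\cap B(\hat y,\ell(J)/2)$, so these sets have bounded overlap. In the last two cases, the required bound follows from the regularity of $E$. ∎

## 8. Proofs of the main results

**Proof of Theorem 2.** Let $A_0$ be as in (2.1), and let $L_0$ be its operator.

(a) A compact subset of $F$ is visible for $L$. By Lemma 9, a further subset is visible for $L_0$. Apply Propositions 10 and 11.

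(b) The matrix $A_0$ is smooth DKP in $D$. To check this on a ball $B(y,r)$ with $y\in\partial D$, use the Carleson condition in $\Omega$ if $\delta(y)\le10r$, and use $|\nabla A_0|\lesssim1/\delta$ otherwise.

By (F5), the elliptic measure of $L_0$ in $D$ has density at least $c$ on a compact subset of $F$ of measure at least $\sigma(F)/2$. By the maximum principle, this subset is visible for $L_0$ in $\Omega$. Apply Lemma 9. ∎

**Proof of Theorem 1.** (a)⇒(c). Normalize $\delta(X)=1$, and let $\hat x\in E$ be nearest to $X$. Since $|u(X)|\le N_*u$ on $E\cap B(\hat x,1)$, solvability gives $|u(X)|\le C\|f\|_p$. Thus $\omega^X=k\,d\sigma$ with $\|k\|_{p'}\le C$. By (F3), $\omega^X(B(\hat x,2))\ge c$. Hölder's inequality now shows that $k\ge c'$ on a subset of $E\cap B(\hat x,2)$ of measure at least $c'$. Apply Theorem 2(a).

(c)⇒(b). Given $X$, apply Theorem 2(b) at the point $X'\in[X,\hat x]$ with $\delta(X')=\delta(X)/(2M)$, and use Harnack's inequality. This gives a subset of $\Delta_X=E\cap B(\hat x,10\delta(X))$, of measure at least $c\,\delta(X)^n$, on which $\omega^X\ge c\,\delta(X)^{-n}\sigma$. So there are $\eta,c_0>0$ such that, whenever $\delta(X)<\operatorname{diam}E$,
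$$S\subset\Delta_X,\quad\sigma(S)\ge(1-\eta)\sigma(\Delta_X)\quad\Longrightarrow\quad\omega^X(S)\ge c_0 .$$
This is the criterion of Bennewitz and Lewis [BL]. It implies weak-$A_\infty$ for any elliptic operator on an open set with ADR boundary [HL, §3].

(b)⇒(a) holds in the same generality [HL, §4]. Under the corkscrew condition, the geometric equivalence (c)⇔(d) is proved in [HM, AHMMT]. ∎

**Proof of Corollary 3.** By Harnack's inequality, we may move $X$ within its component. Every subset of $\{d\omega^X/d\sigma>0\}$ of positive measure contains a visible set. By Theorem 2(a), it meets the boundary of a chord-arc subdomain in positive measure. Almost every boundary point of a chord-arc domain has a tangent plane, and is therefore the vertex of an interior cone.

Conversely, the cone vertices are covered by the boundaries of countably many bounded Lipschitz subdomains of the component. By Theorem 2(b), every set of cone vertices of positive measure meets $\{d\omega^X/d\sigma>0\}$ in positive measure. ∎

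**Proof of Theorem 4.** Under the oscillation hypothesis, $A_0$ is a Carleson perturbation of $A$ in the sense of [FKP]. By [CHM, Theorems 1.1 and 1.2], the Carleson estimates for $L$ imply that the elliptic measure $\omega_0$ of $L_0$ has a strong corona decomposition.

This implies the following. Apart from a packing family, the dyadic cubes split into trees whose tops pack. For each tree there are a pole $X$, with $\ell(\text{top})\lesssim\delta(X)\lesssim\operatorname{diam}E$, and a number $m>0$, such that
$$\omega_0^X(Q)\approx\omega_0^X(4B_Q)\approx m\,\ell(Q)^n$$
for all cubes $Q$ of the tree.

Discard a bounded number of initial generations of each tree. By (F4), Theorem 6 applies to $G_0(X,\cdot)/m$ on the remaining subtrees. Hence, for every $\Theta$, the cubes that are not $\Theta$-flat pack. By (F1), $E$ is UR. ∎
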